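\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theor}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{{\rm P}}
\newcommand{\EE}{{\rm E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}

\title{Uniform Chi-Square Bounds for Symmetry Hypotheses\\ and Weak Principal Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider hypotheses on principal components that leave some directions unspecified: a loading vanishes, several eigenvalues coincide, several populations have the same principal components. When eigenvalues are close, the unspecified directions are weakly identified and Wilks' theorem fails. We prove that it survives as an inequality. The result covers, in any regular parametric model, any hypothesis stating that the parameter has a given compact symmetry with unspecified orientation. In the Gaussian shift experiment, the likelihood ratio statistic of such a hypothesis is stochastically smaller than a chi-square variable whose number of degrees of freedom is the codimension. This holds at every null point, singular or not. In regular models, the same bound holds asymptotically and uniformly. We use it to build sign and signed-rank tests for all the hypotheses above. They need no moment assumption and have asymptotic size~$\alpha$ uniformly over all spectra. With suitable scores, they are locally asymptotically maximin at regular null points, or at least as efficient there as the Gaussian tests under every radial density. The special case of a fully specified direction answers a question of Paindaveine, Remy and Verdebout.
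\end{abstract}

\noindent{\it MSC subject classifications:} Primary 62F05, 62H25; secondary 62G10, 53A10.

\noindent{\it Keywords:} Common principal components, Likelihood ratio tests, Minimal varieties, Signed-rank tests, Weak identifiability.

\section{Introduction}\label{sec:intro}

Classical inference for principal components rests on a short list of chi-square tests. One tests that some eigenvalues are equal (Anderson, 1963), that a principal direction or subspace satisfies linear constraints, for instance that some loadings vanish (Tyler, 1981), or that several populations share some or all of their principal components (Flury, 1988). In each case, the number of degrees of freedom is the number of constraints. The usual justification keeps the spectrum fixed, and requires the eigenvalues involved to be separated from the others. Rank-based procedures, such as those of Hallin, Paindaveine and Verdebout (2010, 2013), are derived in the same framework.

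Eigenvalue gaps may well be of the order of the sampling error, in which case the principal directions are \emph{weakly identified}. Paindaveine, Remy and Verdebout (2020a) showed that Anderson's test of the hypothesis that the first principal direction is a given vector~$\theta_0$ then strongly overrejects, whereas a Gaussian score test keeps its level. Paindaveine, Remy and Verdebout (2020b) obtained a sign test that also resists heavy tails. They asked for signed-rank tests with the same two properties that would dominate the Gaussian tests in efficiency. Both papers exploit the fact that the null hypothesis specifies the direction completely, since being an eigenvector is then a linear constraint on the scatter matrix. Fully specified directions and subspaces are also the subject of the high-dimensional sign tests of Wang, Yang and Han (2026).

The other hypotheses on the list are harder. Under the null hypothesis, they contain a nuisance direction that cannot be estimated consistently when gaps are small. The null set is curved and has singular points, and the limiting distribution of the likelihood ratio statistic depends on gaps that cannot be estimated accurately enough. One could test every admissible direction with the tests above, but this spends $p-1$ degrees of freedom on the single constraint that a loading vanishes. In dimension $p=10$, the $5\%$ critical value is then $16.92$ instead of~$3.84$.

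Near singular points, chi-square critical values can in general be too small as well as too large (Drton, 2009; Mitchell, Allman and Rhodes, 2019). Andrews and Mikusheva (2016) obtained valid critical values from a bound on the curvature of the null set. These exceed the chi-square ones and deteriorate as the curvature grows; see Bei and Navjeevan (2026) for recent work near degenerate points. The main case in which the chi-square bound is known to hold everywhere is the hypothesis that a matrix has reduced rank, under a Kronecker covariance structure (Schott, 1984; Cragg and Donald, 1993). It underlies the validity of the subvector Anderson--Rubin test with weak instruments (Guggenberger, Kleibergen, Mavroeidis and Chen, 2012). For equality of eigenvalues, the effect of small gaps was studied in Tyler (1983) and Bernard and Verdebout (2024). We know of no general principle behind such results, and of no sharp uniform bound for loadings or common principal components in arbitrary dimension.

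The present paper provides this principle. All the hypotheses above, reduced rank included, state that the parameter is \emph{symmetric, with unspecified orientation}. A scatter matrix has an eigenvector in a given subspace, for instance, if and only if it is invariant under the reflection along some vector of that subspace. We show that, for every hypothesis of this kind, Wilks' distribution is an upper bound, uniformly over the null set. Weak identifiability can thus make the likelihood ratio test conservative, but asymptotically never liberal, and no adjustment of the critical value is needed. The bound applies to any criterion that is locally quadratic for an invariant metric. This allows us to build sign and signed-rank tests that are valid for all spectra and under heavy tails, with no loss of efficiency in classical scenarios.

The proof is geometric and uses several known ideas. That symmetry forces mean curvature to vanish is classical for smooth submanifolds (see Hsiang and Lawson, 1971). The distance from a Brownian motion to a smooth minimal submanifold can be controlled by Laplacian comparison (see Thompson, 2016). By another method, Klartag (2018) proved the analogue of our Theorem~\ref{th:gauss} for zero sets of holomorphic maps. We need to handle singular sets and all their limits under rescaling, and for this we use the weak notion of minimality of White (2016), which is close to the viscosity approach of Ambrosio and Soner (1996). The key step is to show that symmetry hypotheses are minimal in this sense at all their points, including the singular ones.

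The paper is organized as follows. Section~\ref{sec:gauss} defines symmetry hypotheses and gives the exact Gaussian inequality. Section~\ref{sec:wilks} turns it into a uniform asymptotic bound. Section~\ref{sec:tests} introduces the sign and signed-rank tests, whose null and non-null properties are derived in Section~\ref{sec:prop}. Section~\ref{sec:end} concludes. The proofs are in the appendix.

\section{Symmetry hypotheses in Gaussian shift experiments}\label{sec:gauss}

Let $\Theta$ be an $N$-dimensional Riemannian manifold without boundary, and let $G$ be a compact Lie group, possibly finite, that acts smoothly on~$\Theta$ by isometries. The symmetries of $\vt\in\Theta$ form its stabilizer $G_\vt:=\{g\in G:g\vt=\vt\}$.

\begin{Def}\label{def:sym}
Let $c\in\{1,\ldots,N\}$. A non-empty closed set $A\subset\Theta$ is a \emph{symmetry hypothesis with codimension at most~$c$} if
\begin{itemize}
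\item[(S1)] $A$ is invariant under~$G$;
\item[(S2)] every continuous path that starts in~$A$, and along which the stabilizer is constant, stays in~$A$;
\item[(S3)] every non-empty relatively open subset of~$A$ has Hausdorff dimension at least~$N-c$.
\end{itemize}
A point of~$A$ is \emph{regular} if, near this point, $A$ is a smooth submanifold with codimension~$c$.
\end{Def}

Condition~(S3) only fixes the number of degrees of freedom. The basic example of a closed set satisfying (S1)--(S2) is, for a closed subgroup~$K$ of~$G$,
\[
A_K:=\{\vt\in\Theta:\ gKg^{-1}\subset G_\vt\ \text{ for some }g\in G\}.
\]
In the examples below, $\cV_p$ is the set of \emph{shape matrices}, that is, of symmetric positive definite $p\times p$ matrices with determinant one ($p\geq2$). Orthogonal matrices act on it by $V\mapsto OVO'$. We write $\lambda_1(V)\geq\ldots\geq\lambda_p(V)$ for the eigenvalues of~$V$ and $P_\cS$ for the orthogonal projection onto a subspace~$\cS$.

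\medskip\noindent{\bf (E1) Linear constraints on a principal subspace.} Fix subspaces $\cE_1\subset\cE_2$ of~$\R^p$ with dimensions $a$ and $p-b$, where $a+b\geq1$, and an integer $q\in[1,p-1]$ with $a\leq q\leq p-b$. The hypothesis is that $V$ has a $q$-dimensional invariant subspace~$\cS$ with $\cE_1\subset\cS\subset\cE_2$. This is~$A_K$, where $G$ consists of the orthogonal matrices that preserve $\cE_1$ and~$\cE_2$, and $K=\{I_p,2P_\cS-I_p\}$. Here,
\[
c=q(p-q)-(q-a)(p-q-b).
\]
The choice $q=1$, $a=0$ puts $b$ linear constraints on the loadings of a principal direction, and gives $c=b$. The choice $\cE_1=\cE_2={\rm span}(\theta_0)$ states that $\theta_0$ is an eigenvector.

\medskip\noindent{\bf (E2) Equality of eigenvalues.} The hypothesis is $\lambda_{j+1}(V)=\ldots=\lambda_{j+q}(V)$, with $q\geq2$, $G=O(p)$ and $c=q(q+1)/2-1$. The stabilizer of~$V$ determines its eigenspaces. Distinct eigenvalues therefore cannot meet along a path with constant stabilizer, which gives~(S2).

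\medskip\noindent{\bf (E3) Common principal components.} Let $\Theta=\cV_p^m$ with $m\geq2$, and let $G=O(p)$ act on all factors simultaneously. The hypothesis is that there is an orthogonal decomposition $\R^p=\cS_1\oplus\ldots\oplus\cS_d$, with $d\geq2$ and given dimensions $q_1,\ldots,q_d$, into subspaces that are invariant under each of $V_1,\ldots,V_m$. This is~$A_K$ with $K=\{\sum_i\pm P_{\cS_i}\}$, and $c=(m-1)\sum_{i<l}q_iq_l$. It includes the full, partial and common space models of Flury (1988).

\medskip\noindent{\bf (E4) Envelopes and reduced rank.} In multivariate regression with a $p\times r$ coefficient matrix~$\beta$ and error covariance matrix~$\Sigma$, the group $O(p)$ acts by $(\beta,\Sigma)\mapsto(O\beta,O\Sigma O')$. The envelope hypothesis of Cook, Li and Chiaromonte (2010) is that a $q$-dimensional invariant subspace~$\cS$ of~$\Sigma$ contains the columns of~$\beta$. It is~$A_K$ with $K=\{I_p,2P_\cS-I_p\}$ and $c=r(p-q)$. The hypothesis ${\rm rank}(\beta)\leq q<\min(p,r)$ is~$A_K$ with $K=O(p-q)$ and $c=(p-q)(r-q)$.

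\medskip
Let us check the codimensions. In (E1), (E3) and the envelope model, the points at which all spectra are simple are dense in~$A$, as is seen by perturbing eigenvalues in bases adapted to the invariant subspaces. Near such a point, each invariant subspace is spanned by one of finitely many selections of eigenvectors. Each selection maps matrices smoothly to subspaces or decompositions, and this map is a submersion since it commutes with small rotations. Now, the $q$-dimensional subspaces form a manifold of dimension $q(p-q)$, those between $\cE_1$ and $\cE_2$ form one of dimension $(q-a)(p-q-b)$, and the decompositions in~(E3) form one of dimension $\sum_{i<l}q_iq_l$. Thus $A$ is locally a finite union of submanifolds with the stated codimension, and a point of~$A$ that lies on as few of them as possible is regular. In (E2) and the rank model, the points with no additional tie, or with rank exactly~$q$, are regular and dense.

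Our main result concerns the experiment in which one observes $\mu+Z$, with $Z$ standard normal in~$\R^N$. The likelihood ratio statistic for $\mu\in A$ is then $\dist^2(\mu+Z,A)$. We write $\chi^2_c(\delta)$ for a chi-square variable with $c$ degrees of freedom and non-centrality parameter~$\delta$, and $\chi^2_{c,1-\alpha}$ for the upper $\alpha$-quantile of $\chi^2_c:=\chi^2_c(0)$. Throughout, $\alpha\in(0,1)$.

\begin{Theor}\label{th:gauss}
Let $A$ be a symmetry hypothesis with codimension at most~$c$ in the Euclidean space~$\R^N$. Then, for any $\mu\in\R^N$ and $s>0$,
\begin{equation}\label{eq:main}
\PP\big[\dist^2(\mu+Z,A)>s\big]\leq\PP\big[\chi^2_c\big(\dist^2(\mu,A)\big)>s\big].
\end{equation}
In particular, the likelihood ratio test with critical value $\chi^2_{c,1-\alpha}$ has level~$\alpha$.
\end{Theor}

The bound involves neither~$N$ nor the curvature of~$A$, which is typically unbounded. It is an equality when $A$ is a linear subspace with codimension~$c$.

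Two remarks show what the assumptions achieve. First, \eqref{eq:main} fails for a half-line in~$\R^2$. At its endpoint, the statistic is an equal mixture of $\chi^2_1$ and~$\chi^2_2$, so that the nominal $5\%$ test rejects with probability~$9.8\%$. This is the local form of the hypothesis that $\theta_0$ is the \emph{first} principal direction when $p=2$, and we return to it in Section~\ref{sec:tests}. Second, vanishing mean curvature, on which the proof rests, is necessary. Suppose that all dilates of a smooth closed submanifold~$A$ with codimension~$c$ satisfy~\eqref{eq:main}, and let $u:=\dist^2(\cdot,A)$. Then $\EE[u(\mu+\sigma Z)]\leq u(\mu)+c\sigma^2$ for all~$\sigma>0$, hence $\Delta u\leq2c$ near~$A$. For a unit normal~$\nu$ at~$x$, with principal curvatures~$k_i$, one has $\Delta u(x+t\nu)=2c-2t\sum_ik_i+O(t^2)$. Since $t$ can have either sign, $\sum_ik_i=0$.

\section{Wilks' theorem as a uniform bound}\label{sec:wilks}

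To obtain uniform statements, we consider arbitrary sequences $(\vt_n)$ of true values. We assume either that $(\vt_n)$ stays in a compact set, or that $\Theta$ is homogeneous, in the sense that its isometry group is transitive. Identify each tangent space $T_{\vt_n}\Theta$ isometrically with~$\R^N$, and let $\vt_n(h):=\exp_{\vt_n}(h/\sqrt n)$. We consider statistics $Q_n(\vt)$, $\vt\in\Theta$, that satisfy the following condition.
\begin{itemize}
\item[(Q)] For any~$l$ and any convergent sequences $h_{n1}\to h_1,\ldots,h_{nl}\to h_l$ in~$\R^N$, the random vector $(Q_n(\vt_n(h_{ni})))_{i\leq l}$ converges in distribution to $(\|Z-h_i\|^2)_{i\leq l}$.
\end{itemize}
Probabilities are understood as outer probabilities where needed.

\begin{Theor}\label{th:unif}
Assume~(Q). For each~$n$, let $\Omega_n\subset\Theta$ be an open set that contains the ball with center~$\vt_n$ and radius~$\rho_n$, where $\sqrt n\rho_n\to\infty$. Let $A_n\ni\vt_n$ be a symmetry hypothesis with codimension at most~$c$ in the manifold~$\Omega_n$, for a group that may depend on~$n$. Then, for any $s>0$,
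\[
\limsup_{n\to\infty}\,\PP\Big[\inf_{\vt\in A_n}Q_n(\vt)>s\Big]\leq\PP[\chi^2_c>s].
\]
\end{Theor}

No condition is placed on the way $\vt_n$ approaches singular points, so that there is no need to distinguish between regimes of weak identifiability.

The first application is to likelihood ratios. Consider a model with log-likelihood~$\ell_n$, and endow~$\Theta$ with its Fisher information metric, assumed smooth and positive definite. Transformations of the sample space that preserve the model then act on~$\Theta$ by isometries. Call the model \emph{regular} if, under any convergent sequence~$(\vt_n)$ of true values, there are asymptotically standard normal vectors~$Z_n$ such that, for any bounded~$(h_n)$,
\[
\ell_n(\vt_n(h_n))-\ell_n(\vt_n)=h_n'Z_n-\tfrac12\|h_n\|^2+o_\PP(1),
\qquad
\sup_\Theta\ell_n-\ell_n(\vt_n)=\tfrac12\|Z_n\|^2+o_\PP(1).
\]
These are the usual expansions for the unrestricted model. They do not involve the null hypothesis.

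\begin{Theor}\label{th:lr}
In a regular model, let $A$ be a symmetry hypothesis with codimension at most~$c$. Then, for any compact set $C\subset A$,
\[
\limsup_{n\to\infty}\ \sup_{\vt\in C}\ \PP_\vt\Big[2\big(\sup_\Theta\ell_n-\sup_A\ell_n\big)>\chi^2_{c,1-\alpha}\Big]\leq\alpha.
\]
\end{Theor}

For hypotheses on shape matrices, the restriction to compact sets is removed in Theorem~\ref{th:null} below.

\section{The proposed sign and signed-rank tests}\label{sec:tests}

Consider $m\geq1$ independent centered elliptical samples
\[
X_{ji}=\sigma_jV_j^{1/2}Y_{ji},\qquad i=1,\ldots,n_j,\quad j=1,\ldots,m,
\]
where $\sigma_j>0$, $V=(V_1,\ldots,V_m)\in\cV_p^m$, $n=\sum_jn_j$ and $n_j/n\to r_j>0$. The $Y_{ji}$'s are independent, with spherical densities $f_j(\|y\|)$ that do not depend on~$n$. We make the following assumption, which involves no moments.
\begin{itemize}
\item[(F)] Each $f_j$ is positive and continuously differentiable on $(0,\infty)$, and $\kappa_j(r):=-rf_j'(r)/f_j(r)$ satisfies $\EE[\kappa_j^2(\|Y_{j1}\|)]<\infty$.
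\end{itemize}
All statistics below are scale invariant, so we take $\sigma_j=1$ and denote the law of the data by~$\PP_V$.

Choose score functions $J_j:(0,1)\to[0,\infty)$ that are continuous, non-decreasing, square-integrable and not identically zero. For a candidate value~$V_j$, let $U_{ji}$ be the unit vector in the direction of $V_j^{-1/2}X_{ji}$. Let $R_{ji}$ be the rank of $\|V_j^{-1/2}X_{ji}\|$ within the $j$th sample, with ties broken by index. Writing $\|\cdot\|$ for the Frobenius norm of a matrix, put
\begin{equation}\label{eq:Q}
\begin{gathered}
S_{nj}(V_j):=\frac1{\sqrt{n_j}}\sum_{i=1}^{n_j}J_j\Big(\frac{R_{ji}}{n_j+1}\Big)\Big(U_{ji}U_{ji}'-\frac1pI_p\Big),\\
Q_n(V):=\sum_{j=1}^m\frac{p(p+2)}{2\int_0^1J_j^2}\,\|S_{nj}(V_j)\|^2.
\end{gathered}
\end{equation}
Each term of~$Q_n$ is the distribution-free statistic of Hallin and Paindaveine (2006) for a fully specified shape. For a symmetry hypothesis~$A$, the test we propose rejects when
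\begin{equation}\label{eq:test}
T_n(A):=\inf_{V\in A}Q_n(V)>\chi^2_{c,1-\alpha}.
\end{equation}
It requires no estimate of eigenvalue gaps, kurtosis or cross-information. The choice $J_j\equiv1$ gives a sign test. Its distribution does not depend on the radial laws, so that its size and power are as described below for all elliptical distributions without an atom at the center. The $\chi^2_p$ quantile function gives the \emph{van der Waerden} test. For Gaussian samples with sample covariance matrices~$\hat\Sigma_j$, the likelihood ratio test is also of the form~\eqref{eq:test}, with
\begin{equation}\label{eq:QG}
Q_n(V):=\sum_{j=1}^mn_j\Big\{p\log\frac{\tr(V_j^{-1}\hat\Sigma_j)}p-\log\det\hat\Sigma_j\Big\}.
\end{equation}

In (E1), one usually wants to say \emph{which} principal directions span~$\cS$. Let $m=1$ and fix indices $j_1<\ldots<j_q$. For $\eps\geq0$, let $A^\eps$ be the set of shape matrices~$V$ that have a $q$-dimensional invariant subspace~$\cS$ with
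\[
\cE_1\subset\cS\subset\cE_2\qquad\text{and}\qquad\max_{i\leq q}\big|\log\lambda_i(V|_\cS)-\log\lambda_{j_i}(V)\big|\leq\eps.
\]
The \emph{ordered hypothesis} is~$A^0$. With $q=1$, $a=0$ and $j_1=1$, it states that the first principal direction lies in~$\cE_2$. The half-line example shows that $T_n(A^0)$ cannot be compared with a $\chi^2_c$ quantile. We therefore reject the ordered hypothesis when
\begin{equation}\label{eq:ord}
T_n(A^{\eps_n})>\chi^2_{c,1-\alpha},\qquad\text{where }\eps_n\to0\text{ and }\sqrt n\,\eps_n\to\infty.
\end{equation}

\section{Asymptotic properties of the proposed tests}\label{sec:prop}

In this section, either $Q_n$ is given by~\eqref{eq:Q} and (F) holds, or $Q_n$ is given by~\eqref{eq:QG} and the samples are Gaussian. Let $F_j$ be the distribution function of $\|Y_{j1}\|$. In the first case, put
\[
\cJ_j:=\EE\big[J_j(F_j(\|Y_{j1}\|))\,\kappa_j(\|Y_{j1}\|)\big],\qquad w_j:=\frac{r_j\cJ_j^2}{2p(p+2)\int_0^1J_j^2}.
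\]
Lemma~\ref{lem:rank} shows that $w_j>0$. In the second case, put $w_j:=r_j/2$. Let $\cM$ be the space of $m$-tuples~$h$ of symmetric $p\times p$ matrices with trace zero, with the norm defined by $\|h\|_w^2:=\sum_jw_j\|h_j\|^2$, and write
\[
V[h]:=\big(V_j^{1/2}e^{h_j}V_j^{1/2}\big)_{j\leq m}.
\]
We endow $\cV_p^m$ with the Riemannian metric $\sum_jw_j\tr[(V_j^{-1}dV_j)^2]$. This manifold is homogeneous, its exponential map at~$V$ is the diffeomorphism $h\mapsto V[h]$, and its distance satisfies $d_w(V,V[h])=\|h\|_w$. The weights are unknown, but $O(p)$ acts by isometries whatever their values. This is why they need not be estimated, even when the samples have different tails.

Below, $A\subset\cV_p^m$ is a symmetry hypothesis with codimension at most~$c$ for a closed subgroup of~$O(p)$, such as (E1), (E2) or~(E3). We start with the null behavior.

\begin{Theor}\label{th:null}
(i) The test~\eqref{eq:test} satisfies
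\[
\limsup_{n\to\infty}\ \sup_{V\in A}\ \PP_V\big[T_n(A)>\chi^2_{c,1-\alpha}\big]\leq\alpha.
\]
The supremum converges to~$\alpha$ if $A$ has a regular point, as is the case in (E1)--(E3).

(ii) The test~\eqref{eq:ord} satisfies
\[
\lim_{n\to\infty}\ \sup_{V\in A^0}\ \PP_V\big[T_n(A^{\eps_n})>\chi^2_{c,1-\alpha}\big]=\alpha.
\]
\end{Theor}

The suprema are over the whole null hypothesis. Any number of eigenvalues may merge at any rates, and condition numbers may diverge. We turn to power.

\begin{Theor}\label{th:power}
Let $\tau_n\to\tau$ in~$\cM$.
\begin{itemize}
\item[(i)] If $\sqrt n\,d_w(V_n,A)\to\infty$, then the power of~\eqref{eq:test} under~$\PP_{V_n}$ tends to one. Otherwise, no test with uniform asymptotic level~$\alpha$ on~$A$ has power tending to one.
\item[(ii)] Let $V_0$ be a regular point of~$A$, and let $\cT$ be the tangent space at zero to $\{h:V_0[h]\in A\}$. Under $V_0[\tau_n/\sqrt n]$, the statistic $T_n(A)$ converges in distribution to $\chi^2_c(\delta)$, where $\delta:=\min_{h\in\cT}\|\tau-h\|_w^2$.
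\item[(iii)] Let $m=1$ and $A=\{V:V\cS=\cS\}$ for a given subspace~$\cS$ with dimension $q\in[1,p-1]$. Let $(V_{0n})$ be an arbitrary sequence in~$A$. Under $V_{0n}[\tau_n/\sqrt n]$, the statistic $T_n(A)$ converges in distribution to $\chi^2_{q(p-q)}(\delta)$, where $\delta:=2w_1\|(I_p-P_\cS)\tau P_\cS\|^2$.
\item[(iv)] The power of~\eqref{eq:ord} under $\PP_{V_n}$ tends to one if $d_w(V_n,A^0)/\eps_n\to\infty$. If $V_0\in A^0$ and its eigenvalues with indices $j_1,\ldots,j_q$ differ from all the remaining ones, then $V_0$ is a regular point of~$A^0$, and the conclusion of~(ii) holds for $T_n(A^{\eps_n})$ with $\cT$ defined from~$A^0$.
\end{itemize}
\end{Theor}

Uniform validity therefore costs no local power at regular points. Suppose that each $\kappa_j$ is non-negative and non-decreasing, as it is for Gaussian and Student densities, and take $J_j=\kappa_j\circ F_j^{-1}$. Then $\|\cdot\|_w$ is the Fisher information norm of the locally asymptotically normal model (see the proof of Lemma~\ref{lem:rank}). By the classical maximin bound for such models (Lehmann and Romano, 2005, Chapter~13), no test with asymptotic level~$\alpha$ has a minimal limiting power above $\PP[\chi^2_c(\delta)>\chi^2_{c,1-\alpha}]$ over the alternatives with a given value of~$\delta$. In the settings of (ii)--(iv), our tests are thus locally asymptotically maximin among \emph{all} tests, and not only among sign or rank tests.

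Now let $m=1$ and use van der Waerden scores. Under finite fourth moments, the kurtosis-corrected Gaussian tests have the non-centrality parameters above, with $w_1$ replaced by
\[
w_{\rm Gauss}:=\frac{(p+2)(\EE\|Y_{11}\|^2)^2}{2p\,\EE\|Y_{11}\|^4}.
\]
The Chernoff--Savage inequality for shape (Paindaveine, 2006) states that $w_1\geq w_{\rm Gauss}$, with equality only at the Gaussian density. With $\cS={\rm span}(\theta_0)$, Theorems~\ref{th:null} and~\ref{th:power}(iii) hence provide the signed-rank test asked for in Paindaveine, Remy and Verdebout (2020b). The domination holds along every sequence of spectra, whereas it was anticipated there for well-identified directions. For sign scores, $2w_1=p/(p+2)$, which is the factor found in that paper.

Finally, the proof of the upper bound in Theorem~\ref{th:null}(ii) allows $\cE_1$ and~$\cE_2$ to depend on~$n$. Since prescribing the ratio of two loadings of a principal direction is a linear constraint, inverting~\eqref{eq:ord} with $c=1$ gives confidence sets for such a ratio whose asymptotic coverage is at least $1-\alpha$, uniformly over all spectra.

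\section{Conclusions and final comments}\label{sec:end}

When a null hypothesis expresses a symmetry with unspecified orientation, counting constraints gives a valid critical value, however weakly the orientation is identified. This places the known bound for rank tests in a general framework, and extends it to loadings, principal subspaces, multiple eigenvalues, common principal components and envelopes.

We took the centers to be known. This is immaterial for~\eqref{eq:QG}, where $\hat\Sigma_j$ may be centered at the sample mean. More generally, let $\hat V$ be an affine-equivariant, location-invariant shape estimator such that, under sphericity, $\sqrt n\log\hat V$ is asymptotically standard normal in $(\cM,\|\cdot\|_w)$. By equivariance and the delta method, $n\,d_w^2(\hat V,V)$ satisfies~(Q), so that Theorem~\ref{th:unif} applies to it.

The results have limits. The tests can be conservative near singular points, where we establish optimality in rate only. The infimum in~\eqref{eq:test} is a non-convex problem, and validity requires the global minimum. The criterion must be locally quadratic for an invariant metric, which here comes from ellipticity. Lastly, Theorem~\ref{th:gauss} is exact and dimension-free, but its transfer to elliptical samples is asymptotic, with $p$ fixed. It would be interesting to know whether an exact counterpart holds for Wishart matrices.

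\appendix

\section{Proof of Theorem~\ref{th:gauss}}

Throughout, $k:=N-c$. For a self-adjoint operator~$B$, let $\tr_kB$ be the sum of its $k$ smallest eigenvalues, with $\tr_0B=0$. It is the minimum of the trace of~$B$ over $k$-dimensional subspaces. Hence it is continuous, monotone, positively homogeneous and concave in~$B$. We call a closed subset~$A$ of a Riemannian manifold \emph{$k$-minimal} if
\[
\tr_k\nabla^2\varphi(x)\leq0
\]
whenever $\varphi$ is smooth near $x\in A$ and $\varphi|_A$ has a local maximum at~$x$. These are the $(k,0)$ sets of White (2016). The property is local, and it is preserved by isometries and by constant rescalings of the metric. We first consider invariant test functions.

\begin{Lem}\label{lem:inv}
Let $A$ be a symmetry hypothesis with codimension at most~$c$. Let $\Phi$ be smooth and $G$-invariant, and assume that $\Phi|_A$ attains its maximum at~$x$. Then $B:=\nabla^2\Phi(x)$ has at least $k$ non-positive eigenvalues.
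\end{Lem}

\begin{proof}
The group $H:=G_x$ acts on $T_x\Theta$ by linear isometries. It preserves the tangent space~$\mathcal O$ to the orbit~$Gx$ and the orthogonal complement~$\cN$ of~$\mathcal O$. Let $\cN_\rho$ be the open ball with radius~$\rho$ in~$\cN$. The slice theorem (Bredon, 1972, Chapter~VI) states that, for small~$\rho$, the map $[g,v]\mapsto g\exp_xv$ is a $G$-equivariant diffeomorphism from $G\times_H\cN_\rho$ onto an open neighborhood of~$Gx$. In particular, for $v\in\cN_\rho$, the stabilizer of $\exp_xv$ is $H_v:=\{g\in H:gv=v\}$. Let
\[
D:=\{v\in\cN_\rho:\exp_xv\in A\}.
\]
By~(S2), a path in~$\cN_\rho$ that starts in~$D$, and along which $H_v$ is constant, stays in~$D$.

The gradient $\xi:=\nabla\Phi(x)$ belongs to~$\cN$ and is fixed by~$H$. Hence $t\xi\in D$ for small $t>0$, and maximality forces $\xi=0$. By invariance, $\nabla\Phi$ vanishes on the whole orbit, so that $B$ vanishes on~$\mathcal O$. Being self-adjoint, $B$ preserves~$\cN$. It also commutes with the action of~$H$.

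Fix $v\in D\setminus\{0\}$. As $e^{tB}$ is invertible and commutes with~$H$, all vectors
\[
\delta\|v\|\,\frac{e^{tB}v}{\|e^{tB}v\|},\qquad t\geq0,\quad0<\delta\leq1,
\]
have stabilizer~$H_v$. They form a path-connected subset of~$\cN_\rho$ that contains~$v$, so they lie in~$D$. Letting $\delta\to0$, Taylor's formula and maximality give $\langle Be^{tB}v,e^{tB}v\rangle\leq0$. If $v_\beta$ is the component of~$v$ in the eigenspace of~$B$ with eigenvalue~$\beta$, this reads
\[
\sum_\beta\beta e^{2t\beta}\|v_\beta\|^2\leq0\qquad\text{for all }t\geq0.
\]
Letting $t\to\infty$ shows that $v_\beta=0$ for every $\beta>0$. Thus $D$ is contained in the $H$-invariant subspace~$\cN^-$ of~$\cN$ spanned by the eigenvectors with non-positive eigenvalues.

By~(S1), the part of~$A$ in the above neighborhood of~$Gx$ lies in the image of $G\times_H(\cN^-\cap\cN_\rho)$. This is a submanifold with dimension $\dim\mathcal O+\dim\cN^-$, which is the number of non-positive eigenvalues of~$B$. By~(S3), this dimension is at least~$k$.
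\end{proof}

\begin{Lem}\label{lem:min}
A symmetry hypothesis with codimension at most~$c$ is $k$-minimal.
\end{Lem}

\begin{proof}
Suppose that $\varphi|_A$ has a local maximum at~$x_0$, with $\varphi(x_0)=0$ and $\tr_k\nabla^2\varphi(x_0)>0$. Subtracting $\dist^4(\cdot,x_0)$ from~$\varphi$ does not change its Hessian at~$x_0$. We may therefore assume that, on a small compact ball $\mathcal B_{2\rho}$ with center~$x_0$ and radius~$2\rho$, we have $\tr_k\nabla^2\varphi>0$ everywhere and $\varphi\leq-\dist^4(\cdot,x_0)$ at the points of~$A$.

Let $\eta:\R\to[0,\infty)$ be smooth and convex, with $\eta=0$ on $(-\infty,-\rho^4/2]$ and $\eta'>0$ elsewhere. Let $\chi\geq0$ be smooth, supported in the interior of $\mathcal B_{2\rho}$ and equal to one near~$\mathcal B_\rho$. Put $\psi:=\chi\cdot\eta(\varphi)$. This function vanishes in a neighborhood of each point of $A\setminus\mathcal B_\rho$. On $\mathcal B_\rho$,
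\[
\nabla^2\psi=\eta'(\varphi)\nabla^2\varphi+\eta''(\varphi)\,d\varphi\otimes d\varphi\geq\eta'(\varphi)\nabla^2\varphi.
\]
Consequently, $\tr_k\nabla^2\psi\geq0$ on~$A$, with strict inequality wherever $\psi>0$.

Let $\Phi(z):=\int_G\psi(gz)\,dg$, where $dg$ is the Haar probability measure. This function is smooth, invariant and compactly supported, and $\Phi(x_0)>0$. Hence $\Phi|_A$ attains a positive maximum at some~$x$. We have $gx\in A$ for all~$g$, and $\psi(gx)>0$ for a set of~$g$ with positive measure. Since $\tr_k$ is concave and $G$ acts by isometries,
\[
\tr_k\nabla^2\Phi(x)\geq\int_G\tr_k\nabla^2\psi(gx)\,dg>0.
\]
This contradicts Lemma~\ref{lem:inv}.
\end{proof}

\begin{Lem}\label{lem:heat}
Every non-empty closed $k$-minimal set $A\subset\R^N$ satisfies~\eqref{eq:main}.
\end{Lem}

\begin{proof}
Let $u:=\dist^2(\cdot,A)$. The function $u(y)-\|y\|^2$ is an infimum of affine functions, hence is concave. By Alexandrov's theorem, $u$ has a second-order Taylor expansion at almost every~$y$, with a Hessian $B(y)\leq2I_N$. Moreover, the distributional Laplacian of~$u$ is the sum of $\tr B(y)\,dy$ and a non-positive singular measure (Evans and Gariepy, 1992, Sections~6.3--6.4).

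Fix such a point~$y$ and a nearest point $x\in A$. Then $\nabla u(y)=2(y-x)$, so that $\|\nabla u(y)\|^2=4u(y)$. For $\delta>0$, the polynomial
\[
\psi(z):=u(y)+\nabla u(y)'(z-y)+\tfrac12(z-y)'(B(y)-\delta I_N)(z-y)
\]
is at most~$u$ near~$y$. For $\tilde x\in A$ near~$x$, it follows that
\[
\psi(\tilde x+y-x)\leq u(\tilde x+y-x)\leq\|y-x\|^2=\psi(y).
\]
Thus the restriction of $\psi(\cdot+y-x)$ to~$A$ has a local maximum at~$x$, and $\tr_k(B(y)-\delta I_N)\leq0$. Letting $\delta\to0$ and bounding the $c$ other eigenvalues by~$2$, we obtain $\tr B(y)\leq2c$. Therefore
\begin{equation}\label{eq:weak}
-\int\nabla u'\,\nabla\zeta\leq2c\int\zeta
\end{equation}
for every smooth compactly supported $\zeta\geq0$. Since $\|\nabla u\|$ grows at most linearly, truncation and mollification extend~\eqref{eq:weak} to locally Lipschitz $\zeta\geq0$ such that $\zeta$ and $\nabla\zeta$ decay exponentially.

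Let $W$ be standard normal in~$\R^c$. For $t>0$ and $r=\|z\|^2$ with $z\in\R^c$, put
\[
\Pi(t,r):=\PP\big[\|z+\sqrt t\,W\|^2>s\big]=\sum_{l=0}^\infty e^{-r/(2t)}\frac{(r/(2t))^l}{l!}\,\PP[\chi^2_{c+2l}>s/t].
\]
The series shows that $\Pi$ is smooth on $(0,\infty)\times[0,\infty)$ and that $\Pi_r\geq0$. It also shows that $\Pi_r$ and $\Pi_{rr}$ are bounded when $t$ is bounded away from zero. The heat equation in~$z$ reads $\Pi_t=c\,\Pi_r+2r\,\Pi_{rr}$.

Let $\gamma_t$ be the density of $\mu+\sqrt t\,Z$, and put $\Psi(t):=\int\Pi(1-t,u)\gamma_t$ for $0<t<1$. Below, the derivatives of~$\Pi$ are evaluated at $(1-t,u)$. We use $\partial_t\gamma_t=\frac12\Delta\gamma_t$, integrate by parts, and apply~\eqref{eq:weak} with $\zeta=\Pi_r\gamma_t$:
\begin{align*}
\Psi'(t)&=-\int\Pi_t\gamma_t-\frac12\int\Pi_r\nabla u'\,\nabla\gamma_t\\
&=-\int\Pi_t\gamma_t-\frac12\int\nabla u'\,\nabla\zeta+\frac12\int\Pi_{rr}\|\nabla u\|^2\gamma_t\\
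&\leq\int\big(-\Pi_t+c\,\Pi_r+2u\,\Pi_{rr}\big)\gamma_t=0.
\end{align*}
Hence $\Psi(t)\leq\Psi(0+)=\Pi(1,u(\mu))$, which is the right-hand side of~\eqref{eq:main}. As $t\to1$, the variable $\Pi(1-t,u(\mu+\sqrt t\,Z))$ tends to one on the event $\{u(\mu+Z)>s\}$. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gauss}]
Combine Lemmas~\ref{lem:min} and~\ref{lem:heat}.
\end{proof}

\section{Proofs of Theorems~\ref{th:unif}--\ref{th:lr}}

We do not need to identify the limits of the rescaled null sets, because they inherit minimality. This stability is known (White, 2016), and we include its short proof.

\begin{Lem}\label{lem:limit}
Let $R_n\to\infty$. Let $g_n$ be Riemannian metrics on the balls $\{\|h\|<R_n\}$ of~$\R^N$ that converge to the Euclidean metric, locally uniformly together with their first derivatives. Let $D_n\ni0$ be relatively closed and $k$-minimal for~$g_n$. Then, along a subsequence, the Euclidean distances $\dist(\cdot,D_n)$ converge locally uniformly to $\dist(\cdot,D)$, where $D\ni0$ is closed and $k$-minimal in~$\R^N$.
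\end{Lem}

\begin{proof}
The distance functions are $1$-Lipschitz and vanish at zero, so a subsequence converges locally uniformly. Let $D$ be the zero set of the limit. Every point of~$D$ is a limit of points of~$D_n$, and every accumulation point of points of~$D_n$ lies in~$D$. Hence the limit is $\dist(\cdot,D)$.

Let $\varphi|_D$ have a local maximum at~$x$. After subtracting $\|\cdot-x\|^4$, we may assume that $x$ is the unique maximizer on $D\cap\mathcal B$, for a small closed ball~$\mathcal B$ centered at~$x$. For large~$n$, let $x_n$ maximize~$\varphi$ on the non-empty compact set $D_n\cap\mathcal B$. The two properties of~$D$ just noted imply that $x_n\to x$. Thus $x_n$ is eventually a local maximizer of $\varphi|_{D_n}$, and $\tr_k\nabla^2_{g_n}\varphi(x_n)\leq0$. Since $g_n$ tends to the Euclidean metric and its Christoffel symbols tend to zero, $\tr_k\nabla^2\varphi(x)\leq0$.
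\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unif}]
Pass to a subsequence along which the probability converges to its upper limit. By compactness or homogeneity, there is $\rho>0$ such that normal coordinates at~$\vt_n$ exist on the ball with radius~$\rho$, and such that the matrix~$\hat g_n$ of the metric in these coordinates has first derivatives that are bounded there, uniformly in~$n$. Also, $\hat g_n(0)=I_N$. Put $R_n:=\sqrt n\min(\rho,\rho_n)$. On $\{\|h\|<R_n\}$, the pull-back by $h\mapsto\vt_n(h)$ of $n$ times the metric is $g_n(h)=\hat g_n(h/\sqrt n)$. These metrics converge as required in Lemma~\ref{lem:limit}. By Lemma~\ref{lem:min}, the set
\[
D_n:=\{h:\|h\|<R_n,\ \vt_n(h)\in A_n\}
\]
is $k$-minimal for~$g_n$. Pass to a further subsequence along which these sets have a $k$-minimal limit $D\ni0$.

Let $(h_i)$ be a dense sequence in~$D$, and choose $h_{ni}\in D_n$ with $h_{ni}\to h_i$. For any~$l$, (Q) and the portmanteau theorem give
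\[
\lim_n\PP\Big[\inf_{A_n}Q_n>s\Big]\leq\limsup_n\PP\Big[\min_{i\leq l}Q_n(\vt_n(h_{ni}))\geq s\Big]\leq\PP\Big[\min_{i\leq l}\|Z-h_i\|^2\geq s\Big].
\]
As $l\to\infty$, the last probability decreases to $\PP[\dist^2(Z,D)\geq s]$. By Lemma~\ref{lem:heat}, applied with $\mu=0$ and thresholds increasing to~$s$, this is at most $\PP[\chi^2_c>s]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lr}]
By compactness, it suffices to consider convergent sequences $(\vt_n)$ in~$C$. Let $Q_n(\vt):=2(\sup_\Theta\ell_n-\ell_n(\vt))$. Regularity gives $Q_n(\vt_n(h_n))=\|Z_n-h_n\|^2+o_\PP(1)$ for bounded~$(h_n)$, hence~(Q). Apply Theorem~\ref{th:unif} with $\Omega_n=\Theta$ and $A_n=A$.
\end{proof}

\section{Proofs of Theorems~\ref{th:null}--\ref{th:power}}

The first lemma concerns a single sample of size~$n$, and we drop the index~$j$. For a symmetric matrix~$h$ with trace zero, write $\tilde S_n(h):=S_n(e^{h/\sqrt n})$, and let $\PP_h$ be the law of the sample under the shape $e^{h/\sqrt n}$. Put $b:=\cJ/(p(p+2))$. Asymptotic linearity for fixed~$h$ is known (Hallin, Oja and Paindaveine, 2006). To obtain uniform and global control, we adapt the convex rank dispersion of Jaeckel (1972) to shape matrices.

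\begin{Lem}\label{lem:rank}
Assume~(F).
\begin{itemize}
\item[(i)] $\cJ\geq p\int_0^1J>0$.
\item[(ii)] If $\tau_n\to\tau$, then $\PP_{\tau_n}$ and $\PP_0$ are mutually contiguous. Under $\PP_{\tau_n}$, $\tilde S_n(0)$ is asymptotically normal in the space of symmetric matrices with trace zero, with mean $b\tau$ and covariance operator $2\int_0^1J^2/(p(p+2))$ times the identity.
\item[(iii)] Under $\PP_0$, for any $R>0$, $\ \sup_{\|h\|\leq R}\|\tilde S_n(h)-\tilde S_n(0)+bh\|=o_\PP(1)$.
\item[(iv)] Under $\PP_0$, for any $R>0$, $\ \inf_{\|h\|\geq R}\|\tilde S_n(h)\|\geq bR-\|\tilde S_n(0)\|-o_\PP(1)$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $Y$ have density $f(\|y\|)$, and write $U:=Y/\|Y\|$ and $\kappa:=\kappa(\|Y\|)$. The vector~$U$ is uniform on the sphere and independent of~$\|Y\|$. For $h$ with trace zero,
\begin{equation}\label{eq:mom}
\EE\big[(UU'-\tfrac1pI_p)\,U'hU\big]=\frac{2h}{p(p+2)}.
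\end{equation}

(i) The density~$g$ of $\log\|Y\|$ satisfies $g'(t)=(p-\kappa(e^t))g(t)$. Thus $g'$ is integrable, and $g$ vanishes at~$\pm\infty$. It follows that $\EE[\kappa-p]=0$ and $\EE[(\kappa-p)1\{\log\|Y\|>t\}]=g(t)\geq0$. The variable $J(F(\|Y\|))$ is a constant plus a non-negative mixture of these indicators. Fubini's theorem gives $\cJ-p\int_0^1J\geq0$.

(ii) The densities $f(\|e^{-h/2}y\|)$ are positive and continuously differentiable in~$h$ for $y\neq0$, and their Fisher information is finite and continuous. The model is therefore locally asymptotically normal (van der Vaart, 1998, Lemma~7.6 and Theorem~7.2), which gives contiguity. The score at zero in the direction~$\tau$ is $\frac12\kappa\,U'\tau U$, with variance $\EE[\kappa^2]\|\tau\|^2/(2p(p+2))$. Let
\[
\psi(y):=J(F(\|y\|))\Big(\frac{yy'}{\|y\|^2}-\frac1pI_p\Big),\qquad S_n^*(h):=\frac1{\sqrt n}\sum_{i=1}^n\psi\big(e^{-h/(2\sqrt n)}X_i\big).
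\]
Under~$\PP_h$, the signs that enter $\tilde S_n(h)$ are independent, uniform, and independent of the radii. Hence
\[
\EE_h\|\tilde S_n(h)-S_n^*(h)\|^2\leq\EE\Big[\Big\{J\Big(\frac{R_1}{n+1}\Big)-J(F(\|Y_1\|))\Big\}^2\Big].
\]
The right-hand side tends to zero. Indeed, the difference tends to zero in probability, and $n^{-1}\sum_iJ^2(i/(n+1))\to\int_0^1J^2$ by monotonicity. By contiguity, for each fixed~$h$,
\begin{equation}\label{eq:hajek}
\tilde S_n(h)=S_n^*(h)+o_\PP(1)\qquad\text{under }\PP_0.
\end{equation}
The claim follows from the case $h=0$, the central limit theorem, \eqref{eq:mom} and Le Cam's third lemma.

(iii) First fix~$h$. Let $\bar\psi$ be smooth, with compact support in $\R^p\setminus\{0\}$ and $\EE\|\psi(Y)-\bar\psi(Y)\|^2\leq\delta$. Replacing $\psi$ by $\bar\psi-\EE\bar\psi(Y)$ changes $S_n^*(h)$ by a term whose second moment under~$\PP_h$ is at most~$\delta$. By contiguity, this term is negligible in $\PP_0$-probability as $n\to\infty$ and then $\delta\to0$. The same is true for $S_n^*(0)$. Taylor's formula and the law of large numbers show that, in $\PP_0$-probability,
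\[
\frac1{\sqrt n}\sum_{i=1}^n\big\{\bar\psi(e^{-h/(2\sqrt n)}X_i)-\bar\psi(X_i)\big\}\to-\tfrac12\EE[D\bar\psi(Y)hY]=-\tfrac12\EE[\bar\psi(Y)\,\kappa\,U'hU],
\]
where we integrated by parts and used $\tr h=0$. By~\eqref{eq:mom}, this limit tends to $-bh$ as $\delta\to0$. With~\eqref{eq:hajek}, we obtain $\tilde S_n(h)=\tilde S_n(0)-bh+o_\PP(1)$.

We turn to uniformity. For a permutation~$\pi$ of $\{1,\ldots,n\}$, let
\[
\Lambda_\pi(h):=\sum_{i=1}^nJ\Big(\frac{\pi(i)}{n+1}\Big)\log\big(X_i'e^{-h/\sqrt n}X_i\big),\qquad\Lambda:=\max_\pi\Lambda_\pi.
\]
By the rearrangement inequality, the maximum at~$h$ is attained when $\pi$ is the vector of ranks used in $\tilde S_n(h)$. For this~$\pi$, the formula for the derivative of the matrix exponential gives
\[
\nabla\Lambda_\pi(h)=-L_{h/\sqrt n}\,\tilde S_n(h),\qquad\text{where }L_av:=\int_{-1/2}^{1/2}e^{ta}v\,e^{-ta}\,dt.
\]
The operator $L_a$ is self-adjoint on the symmetric matrices with trace zero, and tends to the identity as $a\to0$.

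For a unit vector~$x$, the second derivative of $a\mapsto\log(x'e^{-a}x)$ at zero in the direction~$v$ is $x'v^2x-(x'vx)^2\geq0$. Its third derivatives are bounded for $\|a\|\leq1$, uniformly in~$x$. The scores are non-negative and have a bounded average. Hence, for all large~$n$, every function $\Lambda_\pi+\frac12\|\cdot\|^2$ is convex on the ball with radius $R+2$, whatever the data. The gradient of an active function is a subgradient of the maximum, so that
\[
M_n(h):=h+\tilde S_n(0)-L_{h/\sqrt n}\,\tilde S_n(h)
\]
satisfies $\langle M_n(\bar h)-M_n(h),\bar h-h\rangle\geq0$ on this ball. Moreover, $M_n(h)\to\beta h$ in probability for each~$h$, with $\beta:=1+b$.

Fix $\delta\in(0,1/2)$ and a finite $\delta^2$-net of the ball with radius $R+1$. The maximum~$\eta_n$ of $\|M_n(\bar h)-\beta\bar h\|$ over the net is $o_\PP(1)$. Let $\|h\|\leq R$, assume that $v:=M_n(h)-\beta h$ is non-zero, and pick $\bar h$ in the net within $\delta^2$ of $h+\delta v/\|v\|$. Monotonicity gives
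\[
\tfrac\delta2\|v\|\leq\langle v,\bar h-h\rangle\leq\beta\|\bar h-h\|^2+\eta_n\|\bar h-h\|\leq4\beta\delta^2+2\delta\eta_n.
\]
Thus $\sup_{\|h\|\leq R}\|M_n(h)-\beta h\|\leq8\beta\delta+4\eta_n$. Since $\delta$ is arbitrary, $\tilde S_n(0)=O_\PP(1)$, and $L_{h/\sqrt n}$ tends to the identity uniformly on the ball, (iii) follows.

(iv) Let $\|v\|=1$. Each function $t\mapsto\log(X_i'e^{-tv/\sqrt n}X_i)$ is the logarithm of a positive combination of exponentials, hence is convex on~$\R$. So $t\mapsto\Lambda(tv)$ is convex. Since $L_{tv/\sqrt n}\,v=v$, the number $-\langle\tilde S_n(tv),v\rangle$ is a subgradient at~$t$, and is therefore non-decreasing in~$t$. For $t\geq R$,
\[
\|\tilde S_n(tv)\|\geq-\langle\tilde S_n(Rv),v\rangle\geq bR-\|\tilde S_n(0)\|-\sup_{\|h\|\leq R}\|\tilde S_n(h)-\tilde S_n(0)+bh\|.
\]
The claim follows from~(iii).
\end{proof}

\begin{Lem}\label{lem:quad}
In the setting of Section~\ref{sec:prop}, let $(V_n)$ be any sequence in $\cV_p^m$, and let $\tau_n\to\tau$. The laws $\PP_{V_n}$ and $\PP_{V_n[\tau_n/\sqrt n]}$ are mutually contiguous. Under the latter, there are random elements $Z_n$ of~$\cM$ such that $Z_n-\tau$ is asymptotically standard normal in $(\cM,\|\cdot\|_w)$ and, for every $C>0$,
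\begin{equation}\label{eq:quad}
\sup_{h\in\cM}\Big|\min\big\{Q_n(V_n[h/\sqrt n]),C\big\}-\min\big\{\|Z_n-h\|_w^2,C\big\}\Big|=o_\PP(1).
\end{equation}
\end{Lem}

\begin{proof}
If $V_j=V_{nj}^{1/2}e^{a}V_{nj}^{1/2}$, then $V_j^{-1/2}V_{nj}^{1/2}=Oe^{-a/2}$ for an orthogonal matrix~$O$. Neither the ranks nor the Frobenius norms in~\eqref{eq:Q} are affected by~$O$, and \eqref{eq:QG} is affine invariant too. After replacing $X_{ji}$ by $V_{nj}^{-1/2}X_{ji}$, we may thus assume that $V_{nj}=I_p$. Contiguity then follows from Lemma~\ref{lem:rank}(ii), and it suffices to prove~\eqref{eq:quad} for $\tau_n=0$.

For~\eqref{eq:Q}, put $Z_{nj}:=p(p+2)S_{nj}(I_p)/(\cJ_j\sqrt{r_j})$. Apply Lemma~\ref{lem:rank} to each sample, with local parameter $\sqrt{n_j/n}\,h_j$. Part~(ii) gives the limiting law of~$Z_n$, and Part~(iii) gives~\eqref{eq:quad} on each ball $\|h\|_w\leq R$. By Part~(iv), both minima in~\eqref{eq:quad} equal~$C$ everywhere outside this ball, with a probability that tends to one as $n\to\infty$ and then $R\to\infty$.

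For~\eqref{eq:QG}, define $Z_{nj}$ by $\hat\Sigma_j/(\det\hat\Sigma_j)^{1/p}=e^{Z_{nj}/\sqrt n}$. The central limit theorem and the delta method give the limiting law of~$Z_n$. Uniformly for bounded~$h$,
\[
\tr\big(e^{-h_j/\sqrt n}e^{Z_{nj}/\sqrt n}\big)=p+\frac{\|Z_{nj}-h_j\|^2}{2n}+O_\PP(n^{-3/2}),
\]
which gives~\eqref{eq:quad} on balls. The criterion is convex along each ray from $h=0$. When its value at radius~$R$ exceeds both~$C$ and its value at zero, it therefore exceeds~$C$ beyond that radius, and we conclude as before.
\end{proof}

For a non-empty set $A_n\subset\cV_p^m$, let $D_n:=\{h:V_n[h/\sqrt n]\in A_n\}$. Taking infima in~\eqref{eq:quad} yields
\begin{equation}\label{eq:dist}
\min\{T_n(A_n),C\}=\min\{\dist_w^2(Z_n,D_n),C\}+o_\PP(1),
\end{equation}
where $\dist_w$ is the distance in $(\cM,\|\cdot\|_w)$. We prove Theorem~\ref{th:power} first. Its proof does not use Theorem~\ref{th:null}.

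\begin{proof}[Proof of Theorem~\ref{th:power}]
(i) Use~\eqref{eq:dist} at the true value~$V_n$, with $A_n=A$ and $\tau_n=0$. Since $\dist_w(0,D_n)=\sqrt n\,d_w(V_n,A)$, the first claim follows. If this quantity does not diverge, then, along a subsequence, $V_n=V_{0n}[\bar\tau_n/\sqrt n]$ with $V_{0n}\in A$ and $(\bar\tau_n)$ convergent. By mutual contiguity, a test whose power tends to one would also reject with probability tending to one under~$V_{0n}$.

(ii) Use~\eqref{eq:dist} at~$V_0$. Near the origin, $D_n/\sqrt n$ is a fixed submanifold with tangent space~$\cT$. Hence $\dist_w(\cdot,D_n)\to\dist_w(\cdot,\cT)$ locally uniformly. Thus $T_n(A)$ converges in distribution to $\dist_w^2(\tau+Z,\cT)$, which is $\chi^2_c(\delta)$.

(iii) Use~\eqref{eq:dist} at~$V_{0n}$. Since $V_{0n}^{1/2}$ commutes with~$P_\cS$, the set $D_n$ is, for every~$n$, the linear space of all $h$ that commute with~$P_\cS$. Its codimension is $q(p-q)$, and its squared distance to~$\tau$ is the stated~$\delta$.

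(iv) Let $V\in A^\eps$, with associated subspace~$\cS$. Up to a total error of at most~$q\eps$, the ordered log-eigenvalues of $V|_\cS$ are those of~$V$ with indices $j_1,\ldots,j_q$. The log-eigenvalues of $V|_{\cS^\perp}$ match the remaining ones with the same total error. Indeed, each total error is the $L^1$-norm of a difference of counting functions, and these two differences are opposite. Replacing the eigenvalues by their matches, while keeping the eigenvectors, gives a point of~$A^0$ within distance $2q\sqrt{w_1}\,\eps$ of~$V$. Hence $d_w(V_n,A^0)/\eps_n\to\infty$ implies $\sqrt n\,d_w(V_n,A^{\eps_n})\to\infty$, and consistency follows as in~(i).

Near~$V_0$, the spectral subspace with indices $j_1,\ldots,j_q$ is a smooth function of~$V$, and is a submersion as in Section~\ref{sec:gauss}. So $V_0$ is a regular point of~$A^0$. For $V$ in a fixed small neighborhood of~$V_0$ and small~$\eps$, the separation of the eigenvalues forces any $\cS$ as in the definition of~$A^\eps$ to be this spectral subspace. Thus $A^{\eps_n}$ and $A^0$ eventually coincide in this neighborhood, and the proof of~(ii) applies.
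\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:null}]
The lower bounds follow from Theorem~\ref{th:power}(ii) and~(iv) with $\tau_n=0$. For the upper bounds, it suffices to consider an arbitrary sequence $(V_n)$ of null values. Lemma~\ref{lem:quad} shows that (Q) holds in the homogeneous manifold $(\cV_p^m,d_w)$. Part~(i) is then Theorem~\ref{th:unif} with $\Omega_n=\cV_p^m$ and $A_n=A$.

For Part~(ii), we construct a local symmetry hypothesis inside~$A^{\eps_n}$. Let $G$ be the group in~(E1), and let $\cS_n$ be a subspace associated with $V_n\in A^0$. Put $\delta_n:=\eps_n/(2p+1)$ and
\[
\Omega_n:=\Big\{V\in\cV_p:\max_j|\log\lambda_j(V)-\log\lambda_j(V_n)|<\delta_n\Big\}.
\]
This set is open and $G$-invariant. Since $e^{-\|h\|}V_n\leq V_n[h]\leq e^{\|h\|}V_n$, it contains the open ball with center~$V_n$ and radius $\sqrt{w_1}\,\delta_n$. Let $\mathcal L_n$ be the submanifold $\{V\in\cV_p:V\cS_n=\cS_n\}$, let $C_n$ be the connected component of~$V_n$ in $\mathcal L_n\cap\Omega_n$, and let $A_n:=G\,C_n$.

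We check that $A_n$ is a symmetry hypothesis in~$\Omega_n$ with codimension at most~$c$. The set $C_n$ is open in~$\mathcal L_n$ and closed in~$\Omega_n$. As $G$ is compact, $A_n$ is closed in~$\Omega_n$, and it satisfies~(S1). A path in~$\Omega_n$ with constant stabilizer that starts in~$C_n$ remains fixed by $2P_{\cS_n}-I_p$, hence stays in~$C_n$. This gives~(S2). For~(S3), note that matrices with a simple spectrum are dense in~$C_n$. Near such a matrix~$V$, the eigenvectors that span~$\cS_n$ extend smoothly and span a subspace $\cS(\tilde V)$. As in Section~\ref{sec:gauss}, the set $\{\tilde V:\cE_1\subset\cS(\tilde V)\subset\cE_2\}$ is a submanifold through~$V$ with codimension~$c$. If $\tilde V$ lies in it and is close to~$V$, then some $O\in G$ close to the identity maps $\cS(\tilde V)$ onto~$\cS_n$. The matrix $O\tilde VO'$ is then in~$\mathcal L_n$ and close to~$V$, hence in~$C_n$. Thus this submanifold is contained in~$A_n$ near~$V$, which gives~(S3).

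Finally, each function $V\mapsto\log\lambda_i(V|_{\cS_n})$ is continuous on the connected set~$C_n$, and takes its values in a union of $p$ intervals with length~$2\delta_n$. It therefore stays within $2p\delta_n$ of its value $\log\lambda_{j_i}(V_n)$ at~$V_n$, hence within $(2p+1)\delta_n=\eps_n$ of $\log\lambda_{j_i}(V)$. Since $A^{\eps_n}$ is $G$-invariant, this shows that $A_n\subset A^{\eps_n}$. Thus $T_n(A^{\eps_n})\leq\inf_{A_n}Q_n$, and Theorem~\ref{th:unif} applies because $\sqrt n\,\delta_n\to\infty$.
\end{proof}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Ambrosio, L. and Soner, H. M. (1996). Level set approach to mean curvature flow in arbitrary codimension. \emph{J. Differential Geom.} {\bf 43}, 693--737.
\item Anderson, T. W. (1963). Asymptotic theory for principal component analysis. \emph{Ann. Math. Statist.} {\bf 34}, 122--148.
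\item Andrews, I. and Mikusheva, A. (2016). A geometric approach to nonlinear econometric models. \emph{Econometrica} {\bf 84}, 1249--1264.
\item Bei, X. and Navjeevan, M. (2026). Inference under first-order degeneracy. arXiv:2602.07377.
\item Bernard, G. and Verdebout, T. (2024). Power enhancement for dimension detection of Gaussian signals. \emph{Statist. Sinica} {\bf 34}.
\item Bredon, G. E. (1972). \emph{Introduction to Compact Transformation Groups}. Academic Press.
\item Cook, R. D., Li, B. and Chiaromonte, F. (2010). Envelope models for parsimonious and efficient multivariate linear regression. \emph{Statist. Sinica} {\bf 20}, 927--960.
\item Cragg, J. G. and Donald, S. G. (1993). Testing identifiability and specification in instrumental variable models. \emph{Econometric Theory} {\bf 9}, 222--240.
\item Drton, M. (2009). Likelihood ratio tests and singularities. \emph{Ann. Statist.} {\bf 37}, 979--1012.
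\item Evans, L. C. and Gariepy, R. F. (1992). \emph{Measure Theory and Fine Properties of Functions}. CRC Press.
\item Flury, B. (1988). \emph{Common Principal Components and Related Multivariate Models}. Wiley.
\item Guggenberger, P., Kleibergen, F., Mavroeidis, S. and Chen, L. (2012). On the asymptotic sizes of subset Anderson--Rubin and Lagrange multiplier tests in linear instrumental variables regression. \emph{Econometrica} {\bf 80}, 2649--2666.
\item Hallin, M., Oja, H. and Paindaveine, D. (2006). Semiparametrically efficient rank-based inference for shape. II. Optimal R-estimation of shape. \emph{Ann. Statist.} {\bf 34}, 2757--2789.
\item Hallin, M. and Paindaveine, D. (2006). Semiparametrically efficient rank-based inference for shape. I. Optimal rank-based tests for sphericity. \emph{Ann. Statist.} {\bf 34}, 2707--2756.
\item Hallin, M., Paindaveine, D. and Verdebout, T. (2010). Optimal rank-based testing for principal components. \emph{Ann. Statist.} {\bf 38}, 3245--3299.
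\item Hallin, M., Paindaveine, D. and Verdebout, T. (2013). Optimal rank-based tests for common principal components. \emph{Bernoulli} {\bf 19}, 2524--2556.
\item Hsiang, W.-Y. and Lawson, H. B. (1971). Minimal submanifolds of low cohomogeneity. \emph{J. Differential Geom.} {\bf 5}, 1--38.
\item Jaeckel, L. A. (1972). Estimating regression coefficients by minimizing the dispersion of the residuals. \emph{Ann. Math. Statist.} {\bf 43}, 1449--1458.
\item Klartag, B. (2018). Eldan's stochastic localization and tubular neighborhoods of complex-analytic sets. \emph{J. Geom. Anal.} {\bf 28}. arXiv:1702.02315.
\item Lehmann, E. L. and Romano, J. P. (2005). \emph{Testing Statistical Hypotheses}, 3rd ed. Springer.
\item Mitchell, J. D., Allman, E. S. and Rhodes, J. A. (2019). Hypothesis testing near singularities and boundaries. \emph{Electron. J. Stat.} {\bf 13}, 2150--2193.
\item Paindaveine, D. (2006). A Chernoff--Savage result for shape. On the non-admissibility of pseudo-Gaussian methods. \emph{J. Multivariate Anal.} {\bf 97}, 2206--2220.
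\item Paindaveine, D., Remy, J. and Verdebout, T. (2020a). Testing for principal component directions under weak identifiability. \emph{Ann. Statist.} {\bf 48}. arXiv:1710.05291.
\item Paindaveine, D., Remy, J. and Verdebout, T. (2020b). Sign tests for weak principal directions. \emph{Bernoulli} {\bf 26}. arXiv:1812.09367.
\item Schott, J. R. (1984). Optimal bounds for the distributions of some test criteria for tests of dimensionality. \emph{Biometrika} {\bf 71}, 561--567.
\item Thompson, J. (2016). Brownian motion and the distance to a submanifold. \emph{Potential Anal.} {\bf 45}. arXiv:1505.07445.
\item Tyler, D. E. (1981). Asymptotic inference for eigenvectors. \emph{Ann. Statist.} {\bf 9}, 725--736.
\item Tyler, D. E. (1983). The asymptotic distribution of principal component roots under local alternatives to multiple roots. \emph{Ann. Statist.} {\bf 11}, 1232--1242.
\item van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
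\item Wang, Z., Yang, Q. and Han, X. (2026). Robust inference for spiked eigenspace under elliptical distributions. arXiv:2611.00538.
\item White, B. (2016). Controlling area blow-up in minimal or bounded mean curvature varieties. \emph{J. Differential Geom.} {\bf 102}, 501--535.
\end{list}}

\end{document}
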